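\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[left=1.9cm,right=1.9cm,top=2cm,bottom=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\RMod}{\mathrm{RMod}}
\newcommand{\CoEnd}{\mathrm{CoEnd}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Disk}{\mathrm{Disk}}
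\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Intersection pairings and the equivariant self duality of $E_n$]{Intersection pairings on configuration spaces and the equivariant self duality of the little disks operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Koszul self duality of $\Sigma^\infty_+E_n$ is equivariant for the full automorphism group of the operad $E_n$ in spaces. The twist is the suspension of the sphere of binary operations, and no other twist works. We prove a compatible self duality for the configuration module of every topological $n$-manifold, with no framing, smoothness or finiteness assumption.
\end{abstract}
\maketitle

\section{Introduction}

The Koszul self duality of the little disks operad was established in homology by Getzler--Jones \cite{GJ} and for integral chains by Fresse \cite{Fresse}. For the Koszul dual $K$ of operads in spectra \cite{Ching}, Ching--Salvatore \cite{CS} constructed an $O(n)$-equivariant equivalence
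\[\Sigma^\infty_+E_n\simeq s_nK(\Sigma^\infty_+E_n).\]
Malin extended the underlying equivalence to the right modules of configurations in tame, smooth, framed manifolds \cite{Malin1}. In \cite{Malin2} he proved both statements again, without equivariance, by applying Pontryagin--Thom collapse to Fulton--MacPherson compactifications. There $K$ is the coendomorphism operad of the trivial right module, and we use the same definition.

These arguments depend on linear or smooth structures. The operad has further symmetries, given by homomorphisms
\[O(n)\longrightarrow\Top(n)\longrightarrow\Aut(E_n).\]
The last group is the universal structure group for embedding calculus \cite{KK}, and it has no known action on Euclidean space. We show that the self duality respects all of it. Let $\xi$ be the cofiber of $\Sigma^\infty_+E_n(2)\to\bS$. This is an $n$-sphere with an action of $\Aut(E_n)$, which restricts on $\Top(n)$ to the one point compactification of $\R^n$.

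\begin{thm}[Theorem \ref{thm:equivariant} and Proposition \ref{prp:twist}: Equivariant self duality of $E_n$]
For every $n\geq1$ there is an $\Aut(E_n)$-equivariant equivalence of operads
\[\Sigma^\infty_+E_n\simeq s_\xi K(\Sigma^\infty_+E_n).\]
For any group $G\to\Aut(E_n)$, the only invertible $G$-spectrum that can replace $\xi$ in a $G$-equivariant equivalence of this form is $\xi$ itself.
\end{thm}

For $n\geq3$ the theorem also holds after localizing at any set of primes, now for all automorphisms of the localized operad (Proposition \ref{prp:local}).

A tangential structure $\theta\colon B\to B\Aut(E_n)$ determines an operad $E_n^\theta$, and a topological manifold $M$ with a $\theta$-structure determines a right module $E_M$. For $B=B\Top(n)$ this puts no condition on $M$. For compact $L\subset M$, let $E_{M|L}$ be the quotient of $\Sigma^\infty_+E_M$ by the configurations with a point outside $L$, and let $E_{M^+}=\lim_LE_{M|L}$. We write $K_\xi$ for the $\xi$-twisted Koszul dual of a module.

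\begin{thm}[Theorems \ref{thm:operad} and \ref{thm:module}: Self duality of $E_M$]
For every $\theta$ there is an equivalence of operads $\Sigma^\infty_+E_n^\theta\simeq s_\xi K(\Sigma^\infty_+E_n^\theta)$. For every topological $\theta$-manifold $M$ there are compatible equivalences of right modules
\[E_{M^+}\simeq K_\xi(\Sigma^\infty_+E_M),\qquad \Sigma^\infty_+E_M\simeq\colim_LK_\xi(E_{M|L}).\]
If $M$ is tame, the second reads $\Sigma^\infty_+E_M\simeq K_\xi(E_{M^+})$.
\end{thm}

For $B=*$ and $M$ smooth, the last statement is the module theorem of \cite{Malin1,Malin2}. It is false for some manifolds that are not tame (Remark \ref{rem:tame}).

The proof rests on one observation. Two configurations differ exactly when a point of one is missing from the other. These conditions, and all their intersections, can be described up to homotopy using only the maps that forget points. So the Thom class of the diagonal of a configuration space can be written in terms of the unital operad. This gives a symmetric pairing which every automorphism preserves. Verdier duality then shows that the pairing is perfect.

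\section{Related work}

The closest results are those of \cite{CS,Malin1,Malin2} stated above. From \cite{Malin2} we take the plan of making a shift of the trivial module into an $E_n$-coalgebra, and of passing from disks to manifolds by descent. Malin reports there that Lurie announced a similar plan in 2016. The coendomorphism definition of $K$ is due to Lurie and Espic; see \cite{Espic,Malin2}. Our construction of the coalgebra and our proof that it induces an equivalence are different, and we do not assume any earlier self duality theorem.

The idea that Koszul duality of $E_n$-algebras is a form of Verdier duality on the Ran space goes back to Lurie \cite[\S5.5]{HA}. It was developed for factorization algebras by Matsuoka \cite{Matsuoka}. Ayala--Francis \cite{AF1,AF2} prove Poincar\'e/Koszul duality for algebras over smooth manifolds, and our $E_{M^+}$ is modeled on their zero-pointed manifolds. Ward \cite{Ward} studies bar constructions of semidirect product operads with a view to equivariant self duality. The operads $E_n^\theta$ and their modules in the generality used here are those of Krannich--Kupers \cite{KK}. Our use of quasi-units follows Horel--Krannich--Kupers \cite{HKK}, who show that $E_n$ and its nonunital version have the same automorphisms.

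We do not compare our equivalence with that of \cite{CS}, or with the iterated bar construction of \cite{HA}. Nor do we decide whether the equivariance extends to all automorphisms of the spectral operad $\Sigma^\infty_+E_n$.

\section{Outline and conventions}

Sections \ref{sec:operads} and \ref{sec:koszul} fix notation for operads, modules and Koszul duals. Section \ref{sec:pairing} constructs the pairing, and Section \ref{sec:verdier} computes the duality that it defines. The main theorems are deduced in Sections \ref{sec:selfdual} and \ref{sec:modules}.

We work in $\infty$-categories \cite{HTT,HA}. An action of $G$ is a functor on $BG$. We write $\bS[X]=\Sigma^\infty_+X$, we write $\map$ for mapping spectra, and quotients are cofibers. Operads in spaces are unital, and $\Sigma^\infty_+O$ is the stabilization of the nonunital part of $O$. Operads in spectra \cite{CH} come with a specified space of colors, which our maps preserve. Manifolds are topological, second countable and without boundary. A manifold is \emph{tame} if it is the interior of a compact manifold with boundary.

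A \emph{complete cover} of a manifold $X$ is a poset-indexed diagram of open subsets $X_p$ such that $\{p:x\in X_p\}$ is nonempty and cofiltered for each $x\in X$. We use two standard facts.
\begin{itemize}
\item[(C)] For a complete cover, $\colim X_p\simeq X$ \cite[Theorem A.3.1]{HA}, and $\mathcal F(X)\simeq\lim\mathcal F(X_p)$ for every sheaf of spectra $\mathcal F$. The latter holds because the colimit of the sheaves represented by the $X_p$ has contractible stalks, and sheaves on a manifold are hypercomplete \cite[7.2.1.12, 7.2.3.6]{HTT}.
\item[(V)] If $\mathcal G$ is a cosheaf of spectra on $X$, then $Y\mapsto\lim_{C\subset Y}\mathcal G(X)/\mathcal G(X\setminus C)$, with $C$ compact, is a sheaf. This is Verdier duality \cite[Theorem 5.5.5.1]{HA} for $\Sp^\op$.
\end{itemize}

\section{Operads and right modules with tangential structure}\label{sec:operads}

Let $O$ be a unital operad and $\D=\D(O)$ its monoidal envelope. The objects of $\D$ are finite tuples of colors. The letters $U=(b_i)_{i\in I}$ and $V$ always denote tuples indexed by $I$ and $J$, and $U_S$ is the subtuple indexed by $S\subset I$. We have
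\begin{equation}\label{eq:env}
\Map_\D(V,U)\simeq\coprod_{g\colon J\to I}\ \prod_{i\in I}O(V_{g^{-1}(i)};b_i).
\end{equation}
Inserting units gives maps $U_S\to U$. Let $\D^s\subset\D$ be the subcategory in which $g$ is surjective. It is the envelope of the nonunital part of $O$.

\begin{dfn}
The category of \emph{right modules} is $\RMod_O=\Fun(\D^{s,\op},\Sp)$, with the Day convolution
\[(Q\otimes Q')(V)\simeq\bigoplus_{J=J_1\sqcup J_2}Q(V_{J_1})\otimes Q'(V_{J_2}).\]
The free module on $U$ is $F_U=\bS[\Map_{\D^s}(-,U)]$. A \emph{unital module} is a presheaf of spaces $R$ on $\D$ with $R(\emptyset)\simeq*$, for instance $h_U=\Map_\D(-,U)$. It has an underlying right module $\bS[R]$.
\end{dfn}

We keep arity zero for convenience. It splits off every right module, and the unit $\mathbf 1$ is concentrated there.

View a map of spaces $\theta\colon B\to B\Aut(E_n)$ as a diagram of operads, and let $E_n^\theta$ be its colimit. By \cite{KK}, its category of colors is the groupoid $B$, and
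\begin{equation}\label{eq:theta}
E_n^\theta(U;b)\simeq\theta(b)(I)\times\prod_{i\in I}\Map_B(b_i,b).
\end{equation}
For $B=B\Top(n)$, the envelope consists of finite disjoint unions of copies of $\R^n$ and topological embeddings.

A \emph{$\theta$-manifold} is an $n$-manifold $M$ with a lift to $B$ of the tangent classifier $M\to B\Top(n)\to B\Aut(E_n)$. Let $O_M$ be the discrete operad whose colors are the open subsets of $M$ homeomorphic to $\R^n$, with one operation for each inclusion of pairwise disjoint subsets. The $\theta$-structure gives a map $O_M\to E_n^\theta$ \cite[\S5.4.5]{HA}, and hence $\iota\colon\D(O_M)\to\D=\D(E_n^\theta)$. The pairwise disjoint tuples form a sieve in $\D(O_M)$. We identify it with the poset $\Disk(M)$ of \emph{multidisks}: open subsets with finitely many components, each homeomorphic to $\R^n$.

\begin{dfn}
The unital module of a $\theta$-manifold is $E_M=\colim_{A\in\Disk(M)}h_{\iota A}$.
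\end{dfn}

Let $\Conf_J(M)\subset M^J$ be the configuration space. For $X\subset M^J$, let $X_V$ be the homotopy fiber of $X\to B^J$ over $V$. There are equivalences
\begin{equation}\label{eq:conf}
h_{\iota A}(V)\simeq\Conf_J(A)_V,\qquad E_M(V)\simeq\Conf_J(M)_V,
\end{equation}
compatible with open inclusions, disjoint unions and forgetting points. For $B=B\Top(n)$, the first is the usual equivalence given by evaluating embeddings at the origins \cite[\S5.4.2]{HA}. By \eqref{eq:theta}, the total space of $h_{\iota A}$ over $B^J$ is unaffected by a change of tangential structure. Comparing $B$ and $B\Top(n)$ with the structure $M\to B\Aut(E_n)$ gives the general case. The second equivalence follows by (C). Note that $h_U\simeq E_M$ for $M=I\times\R^n$ with a suitable $\theta$-structure.

\section{Koszul duality via right modules}\label{sec:koszul}

Let $O=E_n^\theta$. Right Kan extension identifies $\Fun(B^\op,\Sp)$ with the full subcategory of modules concentrated in arity one. Let $T_b$ be the module corresponding to $\bS[\Map_B(-,b)]$. As $B$ is a groupoid, we may regard $T_b$ as covariant or contravariant in $b$.

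\begin{dfn}
Let $\lambda$ be a local system of invertible spectra on $B$. The operad $s_\lambda K(\Sigma^\infty_+O)$ is the coendomorphism operad of the modules $\lambda_b\otimes T_b$. Its colors are $B$, and its operations from $U$ to $b$ are
\[\map\Big(\lambda_b\otimes T_b,\ \bigotimes_{i\in I}\lambda_{b_i}\otimes T_{b_i}\Big).\]
For $Q\in\RMod_O$, the right module $K_\lambda(Q)$ over this operad is $U\mapsto\map(Q,\bigotimes_i\lambda_{b_i}\otimes T_{b_i})$.
\end{dfn}

Suppose that $B=*$. For $\lambda=\bS$ this is the Koszul dual of \cite{Malin2}. Since $\lambda$ is invertible, tensoring maps gives a natural equivalence $\CoEnd(\lambda)\otimes\CoEnd(T)\simeq\CoEnd(\lambda\otimes T)$. Thus $s_\lambda$ is the usual operadic suspension $\CoEnd(\lambda)\otimes-$. For $\lambda=S^n$, the module $K_\lambda(Q)$ is the one denoted $s_{(n,n)}K(Q)$ in \cite{Malin2}.

\begin{dfn}
The local system $\xi$ on $B$ is given by $\xi_b=\mathrm{cofib}(\bS[\theta(b)(2)]\to\bS)$.
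\end{dfn}

\section{The intersection pairing}\label{sec:pairing}

We begin with a construction for an arbitrary unital operad $O$. The total cofiber of a cube $H$, contravariant in the subsets $S$ of a finite set, is $H(\emptyset)/\colim_{S\neq\emptyset}H(S)$.

Let $\D^m\subset\Fun([1],\D)$ be the symmetric monoidal subcategory whose objects are the arrows $U_S\to U$, and whose morphisms lie in $\D^s$ on targets. We write objects as marked tuples $(U,S)$. A morphism $(V,S')\to(U,S)$ is then a morphism $f\colon V\to U$ of $\D^s$ with $f(S')\subset S$. For a presheaf of spectra $H$ on $\D^m$, let $\tau H(U)$ be the total cofiber of $S\mapsto H(U,S)$. Taking preimages of markings makes $\tau H$ a right module. Formally, both terms of the cofiber are left Kan extensions along the functor that forgets the marking.

\begin{lem}\label{lem:tau}
The functor $\tau\colon\Fun(\D^{m,\op},\Sp)\to\RMod_O$ preserves colimits, is symmetric monoidal for Day convolution, and commutes with left Kan extension along maps of unital operads.
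\end{lem}

\begin{proof}
It clearly preserves colimits. Let $H$ be the stable presheaf represented by $(U,S)$. Over a point $f\in\Map_{\D^s}(V,U)$, the cube $H(V,-)$ has value $\bS$ on subsets of $f^{-1}(S)$ and $0$ elsewhere. Since $f$ is surjective, the natural map $F_U\to\tau H$ is an equivalence if $S=\emptyset$, and $\tau H=0$ otherwise. Thus on representables $\tau$ is $(U,S)\mapsto\epsilon(S)\wedge F_U$, where $\epsilon(\emptyset)=S^0$ and $\epsilon(S)=*$ for $S\neq\emptyset$. The functor $\epsilon$ to pointed sets is symmetric monoidal and depends only on markings. The remaining claims follow from the universal property of Day convolution.
\end{proof}

\begin{dfn}\label{dfn:phi}
For a unital module $R$, define a presheaf of spaces on $\D^m\times\D^m$ by
\[G_R(U,S;V,S')=R(U\sqcup V_{S'})\times_{R(U_S\sqcup V_{S'})}R(U_S\sqcup V).\]
Let $P_R(U,V)$ be the total cofiber of $\bS[G_R]$ over the pairs $(S,S')$. The \emph{dualizing presheaf} on $\D^s\times\D^s$ is
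\[\Phi=\colim_{N\in\D}P_{h_N}.\]
We write $\Phi_U$ for the right module $\Phi(U,-)$.
\end{dfn}

One should read $G_R$ as the space of pairs of configurations in which the marked points of each avoid the other. The vertex $S=S'=\emptyset$ is $R(U)\times R(V)$, so there is a map $\bS[R(U)]\otimes\bS[R(V)]\to P_R(U,V)$. The definition is symmetric in $U$ and $V$. In particular $\Phi(U,V)\simeq\Phi(V,U)$ as presheaves.

\begin{lem}\label{lem:lax}
The functor $U\mapsto\Phi_U$ from $\D^{s,\op}$ to $\RMod_O$ is lax symmetric monoidal, naturally in $O$.
\end{lem}

\begin{proof}
Take $R=h_N$ and regard the three terms in the pullback as functors on $\D\times\D^{m,\op}\times\D^{m,\op}$. Each is the composite of a symmetric monoidal functor to $\D^\op\times\D$ with the lax symmetric monoidal functor $\Map_\D$. The two maps between them are monoidal. So their pullback is a commutative algebra for Day convolution \cite[\S2.2.6]{HA}. We obtain $\Phi$ by applying $\bS[-]$, the colimit over $N$, and $\tau$ in each of the other two variables. These functors are symmetric monoidal for Day convolution, so $\Phi$ is a commutative algebra. No step involves a choice.
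\end{proof}

For $u\in R(U)$, let $G_R^u$ be the fiber of $G_R(U,S;V,S')\to R(U)$ over $u$. Let $P_R^u(V)$ be the total cofiber of $\bS[G_R^u]$. Then $P_R^u$ is a right module, and
\begin{equation}\label{eq:fibers}
P_R(U,-)\simeq\colim_{u\in R(U)}P_R^u.
\end{equation}
From now on $O=E_n^\theta$.

\begin{lem}\label{lem:local}
Let $M$ be a $\theta$-manifold and $u\in E_M(U)$. Then $P^u_{E_M}(V)=0$ unless $|J|=|I|$. The map $P^{\id}_{h_U}\to P^u_{E_M}$ induced by $u\colon h_U\to E_M$ is an equivalence.
\end{lem}

\begin{proof}
Let $x\in\Conf_I(M)$ be the configuration underlying $u$. Maps that forget points are fibrations \cite{FN}. So the homotopy pullback defining $G_{E_M}$ can be computed strictly on configuration spaces, and so can its fiber over $u$. By \eqref{eq:conf} we get $G^u_{E_M}(U,S;V,S')\simeq(X_{S,S'})_V$, where
\begin{equation}\label{eq:X}
X_{S,S'}=\{y\in\Conf_J(M):x_i\notin y\text{ for }i\in S,\ \ y_j\notin x\text{ for }j\in S'\}.
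\end{equation}
This is the cube of intersections of the open sets $\{x_i\notin y\}$ and $\{y_j\notin x\}$. The complement of their union is the finite set $[x]$ of configurations with the same image as $x$. Hence
\[P^u_{E_M}(V)\simeq\bS[\Conf_J(M)_V]\big/\bS[(\Conf_J(M)\setminus[x])_V].\]
If $|J|\neq|I|$, then $[x]$ is empty. For the second claim, choose a multidisk $A\supset x$ with one point of $x$ in each component. Then $u$ factors through an equivalence $h_U\simeq h_{\iota A}=E_A$. By excision, the displayed quotient is unchanged on replacing $M$ by $A$.
\end{proof}

Let $\mathcal M$ be the full subcategory of unital modules spanned by the $E_M$. It is essentially small and contains $\D$.

\begin{prp}\label{prp:beta}
There is a symmetric map $\beta_R\colon P_R\to\Phi$, natural in $R\in\mathcal M$, such that $P^u_R\to\Phi_U$ is an equivalence for every $u\in R(U)$.
\end{prp}

\begin{proof}
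Let $\mathcal C$ be $\D$ or $\mathcal M$. By \eqref{eq:fibers},
\[\colim_{R\in\mathcal C}P_R(U,-)\simeq\colim_{(R,u)\in\mathcal C_{h_U/}}P_R^u.\]
The indexing category on the right has the initial object $(h_U,\id)$. By Lemma \ref{lem:local}, the diagram is constant. So each term maps to the colimit by an equivalence. It follows that $\Phi\to\colim_{R\in\mathcal M}P_R$ is an equivalence, and we take $\beta_R$ to be the structure maps of this colimit.
\end{proof}

We call the composite $\bS[R(U)]\otimes\bS[R(V)]\to P_R(U,V)\to\Phi(U,V)$ the \emph{intersection pairing} of $R$.

\begin{prp}\label{prp:coalgebra}
The functor $U\mapsto\Phi_U$ is symmetric monoidal, and $\Phi_b\simeq\xi_b\otimes T_b$ naturally in $b\in B$.
\end{prp}

\begin{proof}
We identify $\Phi_U$ with $P^\id_{h_U}$. Clearly $\Phi_\emptyset\simeq\mathbf 1$. By \eqref{eq:env}, the cube $G^\id_{h_{U\sqcup U'}}$ at $V$ is a disjoint union over the decompositions $J=J_1\sqcup J_2$. The corresponding summand is the external product of $G^\id_{h_U}$ at $V_{J_1}$ and $G^\id_{h_{U'}}$ at $V_{J_2}$, included by the lax monoidal structure. Taking total cofibers shows that $\Phi_U\otimes\Phi_{U'}\to\Phi_{U\sqcup U'}$ is an equivalence.

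By Lemma \ref{lem:local}, $\Phi_b$ is concentrated in arity one. At $V=b'$, the square $G^\id_{h_b}$ has final vertex $\Map_B(b',b)$. Its other three vertices all equal the fiber of $\Map_\D(b\sqcup b',b)\to\Map_B(b,b)$ over the identity. By \eqref{eq:theta}, the map from this fiber to the final vertex has fiber $\theta(b)(2)$. So $\Phi|_{B\times B}$ is the left Kan extension of $\xi$ along the diagonal, which is the claim.
\end{proof}

Thus the modules $\xi_b\otimes T_b$ form a nonunital $O$-coalgebra. Equivalently, we have a map of operads
\begin{equation}\label{eq:eta}
\eta\colon\Sigma^\infty_+O\longrightarrow s_\xi K(\Sigma^\infty_+O).
\end{equation}
The restriction of $K_\xi(Q)$ along $\eta$ is the right $O$-module
\[\bK(Q)(U)=\map(Q,\Phi_U).\]

\section{Verdier duality on the Ran space}\label{sec:verdier}

Fix a $\theta$-manifold $M$. For $X\subset M$, let $\Ran X$ be the set of finite subsets of $X$, including the empty set. For a multidisk $A$, let $\langle A\rangle\subset\Ran A$ consist of the subsets meeting every component. The sets $\langle A\rangle$ are a basis for a Hausdorff topology on $\Ran M$. We have $\langle A\rangle\subset\langle A'\rangle$ exactly when $A\subset A'$ is surjective on components. Let $\Disk^s(M)$ be the resulting poset. For $W\subset\Ran M$, write $W^{[J]}$ for its preimage in $M^J$.

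A multidisk $A$ is \emph{round} if it is the image of the open unit balls under an embedding $I\times\R^n\to M$. Let $A_r$ be the image of the balls of radius $r\leq1$. The closure of $\langle A\rangle$ is the set $\langle\bar A\rangle$ of finite subsets of $\bar A$ meeting every component. Radial isotopies of $M$ shrink $\bar A$ to any $\bar A_r$ through the intermediate radii.

\begin{dfn}
For $W\subset\Ran M$ open and $Z\subset\Ran M$ closed, define right modules
\[E(W)=\colim_{\langle A\rangle\subset W}F_{\iota A},\qquad E_{|Z}=E(\Ran M)/E(\Ran M\setminus Z),\qquad E^+(W)=\lim_{Z\subset W}E_{|Z}.\]
The limit runs over closed sets $Z\subset W$ that lie in $\Ran L$ for some compact $L\subset M$. For such an $L$ we put $E_{M|L}=E_{|\Ran L}$, and we put
\[E_{M^+}=E^+(\Ran M)\simeq\lim_LE_{M|L}.\]
\end{dfn}

For a tuple $V$, consider the cosheaf $\mathcal G_V(X)=\bS[(X\cap\Conf_J(M))_V]$ on $M^J$. The sets $\langle A\rangle^{[J]}$ with $\langle A\rangle\subset W$ form a complete cover of $W^{[J]}$, and this remains true if we allow only round $A$. By \eqref{eq:conf} and (C),
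\begin{equation}\label{eq:values}
E(W)(V)\simeq\mathcal G_V(W^{[J]}),\qquad E_{|Z}(V)\simeq\mathcal G_V(M^J)/\mathcal G_V(M^J\setminus Z^{[J]}).
\end{equation}
So $E(W)$ can be computed with round multidisks, and $E(\Ran N)\simeq\bS[E_N]$ for open $N\subset M$.

\begin{lem}\label{lem:collapse}
There is an equivalence $E_{|\langle\bar A\rangle}\simeq\Phi_{\iota A}$, natural in round $A\in\Disk^s(M)$. Its composite with $\bS[E_M]\to E_{|\langle\bar A\rangle}$ is the intersection pairing with $A$.
\end{lem}

\begin{proof}
Let $R_0$ be the unital $O_M$-module with value $*$ on $\Disk(M)$ and empty elsewhere, so that $\iota_!R_0=E_M$. For multidisks $A$ and $C$, the space $G_{R_0}(A,S;C,S')$ is a point if
\begin{equation}\label{eq:admissible}
A_S\cap C=\emptyset\quad\text{and}\quad A\cap C_{S'}=\emptyset,
\end{equation}
and is empty otherwise. Hence $P_{R_0}(A,C)$ is $\bS$ if every component of each multidisk meets the other, and $0$ otherwise. The former happens exactly when $\langle A\rangle$ meets $\langle C\rangle$. So on $\Disk^s(M)\times\Disk^s(M)$, the presheaf $P_{R_0}$ is the quotient of the constant presheaf $\bS$ by its part supported on the pairs with $\langle A\rangle\cap\langle C\rangle=\emptyset$. Left Kan extension in $C$ gives $\iota_!P_{R_0}(A,-)\simeq E_{|\langle\bar A\rangle}$, naturally in $A$. The composite $P_{R_0}\to\iota^*P_{E_M}\to\iota^*\Phi$ now gives a natural map $E_{|\langle\bar A\rangle}\to\Phi_{\iota A}$ that extends the pairing.

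Fix $A$, with its tautological point $u\in E_M(\iota A)$ and configuration of centers $x$. Our map factors through $P^u_{E_M}\simeq\Phi_{\iota A}$. By Lemma \ref{lem:tau}, it suffices to show for each $S$ that
\[\iota_!G_{R_0}(A,S;-)\longrightarrow G^u_{E_M}(\iota A,S;-)\]
is an equivalence of presheaves on $\D^m$. At $(V,S')$, the source is the colimit of the spaces
\[\{y\in\Conf_J(M)\cap\langle C\rangle^{[J]}:y_j\in C_{S''}\text{ for }j\in S'\}_V\]
over the marked multidisks $(C,S'')$ that satisfy \eqref{eq:admissible} with $S''$ in place of $S'$. The open sets in braces form a complete cover of
\[Y(A)=\{y\in\Conf_J(M):y\cap\bar A_S=\emptyset,\ \ y_j\notin\bar A\text{ for }j\in S'\}.\]
Indeed, around a point $y$ one can take small disks about the $y_j$, marked by $S'$. Under \eqref{eq:conf}, the map in question is induced by the inclusion of $Y(A)$ in the space $X_{S,S'}$ of \eqref{eq:X}. That space is the increasing union of the open sets $Y(A_r)$ as $r\to0$. A radial isotopy makes $Y(A)\subset Y(A_r)$ homotopic to a homeomorphism. So the inclusion is an equivalence.
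\end{proof}

\begin{prp}\label{prp:verdier}
There is an equivalence $\bK(E(W))\simeq E^+(W)$, natural in the open set $W\subset\Ran M$.
\end{prp}

\begin{proof}
Let $A$ range over round multidisks with $\langle A\rangle\subset W$. By the Yoneda lemma and the symmetry of $\Phi$,
\[\bK(E(W))(U)\simeq\lim_A\Phi(U,\iota A)\simeq\lim_A\Phi_{\iota A}(U).\]
Lemma \ref{lem:collapse} gives a natural zigzag
\[\bK(E(W))\simeq\lim_AE_{|\langle\bar A\rangle}\longrightarrow\lim_AE^+(\langle A\rangle)\longleftarrow E^+(W).\]
We check on each tuple $V$ that both arrows are equivalences.

A compact subset of $W^{[J]}$ has compact image in $W$, and this image lies in some $\Ran L$. So the sets $Z^{[J]}$ occurring in the definition of $E^+(W)$ are cofinal among compact subsets of $W^{[J]}$. By \eqref{eq:values}, $E^+(W)(V)$ is the value on $W^{[J]}$ of the sheaf that (V) associates to $\mathcal G_V$. The right arrow is therefore an equivalence by (C).

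For the left arrow, the sets $\langle\bar A_r\rangle^{[J]}$ with $r<1$ are cofinal among compact subsets of $\langle A\rangle^{[J]}$. A radial isotopy shows that the complements in $\Conf_J(M)$ of $\langle\bar A\rangle^{[J]}$ and $\langle\bar A_r\rangle^{[J]}$ are equivalent by the inclusion. Thus $E_{|\langle\bar A\rangle}\to E^+(\langle A\rangle)$ is an equivalence.
\end{proof}

\begin{cor}[Alexander duality]\label{cor:alexander}
For compact $L\subset M$, there is an equivalence, natural in $L$,
\[\bK(E_{M|L})\simeq\lim_{N\supset L}\bS[E_N],\]
where $N$ ranges over the open neighborhoods of $L$.
\end{cor}

\begin{proof}
By Proposition \ref{prp:verdier}, $\bK(E_{M|L})$ is the fiber of $E^+(\Ran M)\to E^+(\Ran M\setminus\Ran L)$. Consider the directed set of pairs $(N,L')$ with $L\subset N\subset L'$, where $N$ is open and shrinks and $L'$ is compact and grows. The sets $(L')^J$ are cofinal among compact subsets of $M^J$. The sets $(L')^J\setminus N^J$ are cofinal among compact subsets of $M^J\setminus L^J$. Hence our map is the limit of the maps
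\[E_{|\Ran L'}\longrightarrow E_{|\Ran L'\setminus\Ran N}.\]
The complement of $\Ran L'\setminus\Ran N$ is the disjoint union of the open sets $\Ran M\setminus\Ran L'$ and $\Ran N$. So the fiber of the displayed map is $E(\Ran N)\simeq\bS[E_N]$. Enlarging $L$ restricts the indexing set, which gives naturality.
\end{proof}

\section{Self duality of $E_n$}\label{sec:selfdual}

\begin{thm}[Self duality with tangential structure]\label{thm:operad}
For every $\theta\colon B\to B\Aut(E_n)$, the map \eqref{eq:eta} is an equivalence of operads
\[\Sigma^\infty_+E_n^\theta\xrightarrow{\ \simeq\ }s_\xi K(\Sigma^\infty_+E_n^\theta).\]
\end{thm}

\begin{proof}
Fix $b\in B$. On operations with output $b$, the map $\eta$ is the map of right modules $\eta_b\colon F_b\to\bK(\Phi_b)$ that classifies the identity of $\Phi_b$.

Give $M=\R^n$ a $\theta$-structure with $\iota(M)\simeq b$, and let $A$ be the open unit ball. Since $\Ran\bar A=\{\emptyset\}\sqcup\langle\bar A\rangle$, Lemma \ref{lem:collapse} gives $E_{M|\bar A}\simeq\mathbf 1\oplus\Phi_b$. Open balls are cofinal among the neighborhoods of $\bar A$, so Corollary \ref{cor:alexander} gives
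\[\bK(\mathbf 1\oplus\Phi_b)\simeq\bS[h_b]\simeq\mathbf 1\oplus F_b.\]
Discarding arity zero, we find $\bK(\Phi_b)\simeq F_b$.

We may thus regard $\eta_b$ as an endomorphism of $F_b$. By the Yoneda lemma, it is an equivalence if it is one in arity one. By Proposition \ref{prp:coalgebra}, the functor $b\mapsto\Phi_b$ is the stable Yoneda embedding of $B$ followed by tensoring with the invertible local system $\xi$. So $\bS[\Map_B(b',b)]\to\map(\Phi_b,\Phi_{b'})$ is an equivalence, as required.
\end{proof}

\begin{thm}[Equivariant self duality of $E_n$]\label{thm:equivariant}
There is an $\Aut(E_n)$-equivariant equivalence of operads
\[\Sigma^\infty_+E_n\simeq s_\xi K(\Sigma^\infty_+E_n).\]
\end{thm}

\begin{proof}
Let $O$ range over the groupoid $B\Aut(E_n)$ of operads equivalent to $E_n$. Each has a contractible space of colors. Definition \ref{dfn:phi}, the monoidal structure of Lemma \ref{lem:lax}, and the identification $\Phi_b\simeq\xi\otimes T$ of Proposition \ref{prp:coalgebra} are functorial in $O$. Configuration spaces were used only to check that certain canonical maps are equivalences. Hence $\eta$ is a natural transformation of functors on $B\Aut(E_n)$. It is an equivalence by Theorem \ref{thm:operad} with $B=*$.
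\end{proof}

\begin{prp}[Uniqueness of the twist]\label{prp:twist}
Let $\theta\colon B\to B\Aut(E_n)$ be any map and $\lambda$ a local system of invertible spectra on $B$. If there is an equivalence of operads $\Sigma^\infty_+\theta(b)\simeq s_{\lambda_b}K(\Sigma^\infty_+\theta(b))$ natural in $b$, then $\lambda\simeq\xi$.
\end{prp}

\begin{proof}
Put $\mu=\lambda\otimes\xi^{-1}$. Theorem \ref{thm:equivariant} gives a natural equivalence $\Sigma^\infty_+\theta(b)\simeq s_{\mu_b}\Sigma^\infty_+\theta(b)$. Homology in arity two shows that each $\mu_b$ is equivalent to $\bS$. Composing with the map to the commutative operad gives
\[\Sigma^\infty_+\theta(b)\longrightarrow\CoEnd(\mu_b)\simeq\mathrm{End}(\mu_b^{-1}),\]
that is, a nonunital $\theta(b)$-algebra structure on $\mu_b^{-1}$. In arity two this map is onto on $\pi_0$, and $\Sigma_2$ is transitive on the components of $\theta(b)(2)$. So every binary operation acts by an equivalence.

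Let $X_b$ be the space of nonunital $\theta(b)$-algebras whose underlying spectrum is equivalent to $\bS$ and whose binary operations are equivalences. In such an algebra one of the two generators of $\pi_0$ is a quasi-unit, meaning a unit up to homotopy. By \cite[Theorem 5.4.4.5]{HA}, forgetting the unit identifies the space of unital $E_n$-algebras with the space of nonunital ones that have a quasi-unit. So $X_b$ is the space of unital algebras whose unit map is an equivalence, and it is contractible. Both $\mu^{-1}$ and the constant algebra $\bS$ are sections of the family $X_b$. They are therefore equivalent.
\end{proof}

Localizing $E_n$ produces new automorphisms. Rationally, these are governed by graph homology \cite{FTW}. Our construction respects them too.

\begin{prp}\label{prp:local}
Let $n\geq3$, let $\Lambda\subset\mathbb Q$ be a subring, and let $O$ be the aritywise $\Lambda$-localization of $E_n$. In $\Lambda$-local spectra there is an $\Aut(O)$-equivariant equivalence $\Sigma^\infty_+O\simeq s_\xi K(\Sigma^\infty_+O)$, where $\xi$ is formed from $O(2)$.
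\end{prp}

\begin{proof}
Work throughout in $\Lambda$-local spectra. Definition \ref{dfn:phi} gives a lax symmetric monoidal functor $\Phi^O$, functorially in $O$. The localization $f\colon E_n\to O$ gives a monoidal transformation $\Phi^{E_n}\to f^*\Phi^O$. It also induces equivalences on the suspension spectra of all mapping spaces of the envelopes. So restriction along $f$ is a symmetric monoidal equivalence on right modules, and by the bar construction it does not change colimits of diagrams of spectra indexed by $\D(O)$.

For $E_n$, the three terms in the pullback $G_{h_N}$ have simply connected components. On components, the fibers of the two maps are products of configuration spaces of punctured copies of $\R^n$, which are simply connected too. By the long exact sequences in homotopy, localization preserves this pullback. It follows that $\Phi^{E_n}\to f^*\Phi^O$ is an equivalence.

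Hence $\Phi^O$ is symmetric monoidal, and $\Phi^O_b$ is concentrated in arity one. The calculation in Proposition \ref{prp:coalgebra} gives a canonical map $\xi\to\Phi^O(b,b)$, which is an equivalence by comparison with $E_n$. This defines $\eta$ functorially in $O$. It is an equivalence because it is identified with the localization of $\eta$ for $E_n$.
\end{proof}

\section{Extension to the modules $E_M$}\label{sec:modules}

We use Theorem \ref{thm:operad} to regard $K_\xi(Q)$ as a right $E_n^\theta$-module, that is, as $\bK(Q)$.

\begin{thm}[Self duality of $E_M$]\label{thm:module}
Let $M$ be any topological $\theta$-manifold.
\begin{enumerate}
\item There is an equivalence of right modules $E_{M^+}\simeq K_\xi(\Sigma^\infty_+E_M)$.
\item There is an equivalence of right modules $\Sigma^\infty_+E_M\simeq\colim_LK_\xi(E_{M|L})$, where $L$ ranges over the compact subsets of $M$.
\item If $M$ is tame, then $\Sigma^\infty_+E_M\simeq K_\xi(E_{M^+})$.
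\item If $M$ is closed, the intersection pairing is adjoint to an equivalence $\Sigma^\infty_+E_M\simeq K_\xi(\Sigma^\infty_+E_M)$. This is equivariant for all automorphisms of the unital module $E_M$. In particular, for $B=B\Top(n)$ it is $\mathrm{Homeo}(M)$-equivariant.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{prp:verdier} for $W=\Ran M$.

For (2), use Corollary \ref{cor:alexander}. If $L\subset\operatorname{int}L'$, there are maps
\[\bS[E_{\operatorname{int}L}]\longrightarrow\lim_{N\supset L}\bS[E_N]\longrightarrow\bS[E_{\operatorname{int}L'}]\longrightarrow\lim_{N\supset L'}\bS[E_N].\]
Along a compact exhaustion of $M$, these interleave the two sequences. So the colimit in (2) is $\colim_L\bS[E_{\operatorname{int}L}]\simeq\bS[E_M]$.

For (3), write $M$ as the interior of $\bar M$ and choose a collar of $\partial\bar M$. For small $t>0$, let $L_t$ be the complement of $\partial\bar M\times[0,t)$. These sets are cofinal among compact subsets. Sliding along the collar shows that $E_{M|L_s}\to E_{M|L_t}$ is an equivalence for $s<t$. Thus $E_{M^+}\simeq E_{M|L_t}$, and the colimit in (2) is constant.

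If $M$ is closed, then $E_{M^+}=\bS[E_M]$. The equivalence in (1) is then the limit of the maps $\bS[E_M]\to E_{|\langle\bar A\rangle}\simeq\Phi_{\iota A}$. By Lemma \ref{lem:collapse}, it is adjoint to the intersection pairing. That pairing is natural on $\mathcal M$ by Proposition \ref{prp:beta}, which proves (4).
\end{proof}

\begin{remark}
Let $M$ be tame, smooth and framed, and model $E_M$ by the Fulton--MacPherson module $\mathcal F_M$. In its one point compactification $\mathcal F_{M^+}$, the basepoint and the configurations with a point outside $L_t$ form an open submodule. Flowing along the collar contracts this submodule in each arity. By excision, $E_{M^+}\simeq\Sigma^\infty\mathcal F_{M^+}$ in positive arities. So (3) specializes to the equivalence $\Sigma^\infty_+\mathcal F_M\simeq s_{(n,n)}K(\Sigma^\infty\mathcal F_{M^+})$ of \cite{Malin2}.
\end{remark}

\begin{remark}\label{rem:tame}
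Part (3) fails for the framed manifold $M=\mathbb N\times\R^n$. In arity one it would give $\bigoplus_{\mathbb N}\bS\simeq\map(\prod_{\mathbb N}\bS,\bS)$. Modulo a prime $p$, the left side has countable $\pi_0$. Since $H\mathbb Z$ has finite type, $\prod_{\mathbb N}\bS$ is a Moore spectrum for $\prod_{\mathbb N}\mathbb Z$. So $\pi_0$ of the right side modulo $p$ surjects onto $\mathrm{Hom}(\prod_{\mathbb N}\mathbb Z,\mathbb F_p)$, which is uncountable.
\end{remark}

\end{document}
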